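\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\ol}{\overline}
\newcommand{\poi}{\mathbb{N}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{equation}\noindent(\theequation)\ {\em #1}\par\medskip}

\title{Induced saturation on a near-linear number of vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How many vertices does it take to build a graph with no induced copy of $H$ in which adding or deleting any edge creates one? We prove that $h(\log h)^{O(1)}$ vertices suffice for every sufficiently large $h$-vertex graph $H$ that is neither complete nor edgeless. We also prove that some graphs $H$ require $\Omega(h\sqrt{\log h})$ vertices, even if only one of the two operations is considered. In particular, the conjecture of Fan, Hajebi, Hajebi and Spirkl on deletion-saturated graphs, recently proved by Liu, holds with a bound that is best possible up to the power of the logarithm. Our construction also gives a finite counterpart to a theorem of Bonamy, Groenland, Johnston, Morrison and Scott on infinite graphs: for the same graphs $H$, there is an $H$-free graph on $h^4$ vertices in which every nonempty set of changes, with at most $h^{1/250}$ of them at each vertex, creates an induced copy of $H$.
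\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

We study the quantitative side of the induced saturation problem. A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$. An $H$-free graph $G$ on at least two vertices is \emph{$H$-induced-saturated} if it stops being $H$-free whenever one edge is added or deleted. The notion goes back to Martin and Smith \cite{martin}, whose \emph{induced saturation number} $\operatorname{indsat}(n,H)$ is zero exactly when such a graph exists on $n$ vertices (see \cite{behrens}).

Let us call a graph \emph{nontrivial} if it is neither complete nor edgeless. If $H$ has at least three vertices, then an $H$-induced-saturated graph can exist only if $H$ is nontrivial. For finite graphs this condition is not sufficient, as the four-vertex path shows \cite{martin}. For infinite graphs it is sufficient in a strong sense. A \emph{perturbation} of $G$ is a graph obtained from $G$ by changing the adjacency of a nonempty set of pairs of vertices.

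\begin{theorem}[Bonamy, Groenland, Johnston, Morrison, Scott \cite{bonamy}]\label{thm:infinite}
For every finite nontrivial graph $H$, there is a countably infinite $H$-free graph $G$ such that no perturbation of $G$ with finitely many changed pairs at each vertex is $H$-free.
\end{theorem}

All other graphs in this paper are finite. Fan, Hajebi, Hajebi and Spirkl \cite{asym} proposed to treat the two operations separately. An $H$-free graph is \emph{$H$-deletion-saturated} if it has an edge and the deletion of any edge creates an induced copy of $H$. It is \emph{$H$-addition-saturated} if its complement is $\ol{H}$-deletion-saturated. They conjectured the following, and proved it for several families and for all graphs on at most six vertices. Liu then gave a computer-assisted proof.

\begin{theorem}[Liu \cite{liu}]\label{thm:liu}
For every non-complete graph $H$, there is an $H$-deletion-saturated graph.
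\end{theorem}

Much less is known about how large these graphs have to be. For a few families of graphs $H$ there are small explicit $H$-induced-saturated graphs. Their order is quadratic in $|V(H)|$ for odd cycles \cite{behrens} and linear for long paths \cite{dvorak}; see \cite{axenovich} for further explicit constructions. For even cycles, the first deletion-saturated graphs, due to Fan, Hajebi, Hajebi and Spirkl \cite{halfway}, had doubly exponential order. Those authors asked for a polynomial bound, and remarked that they saw no reason why a linear one should fail. Choi \cite{choi} has since found induced-saturated graphs of linear order for even cycles.

These constructions are tailored to $H$. The proof of Theorem~\ref{thm:liu} covers all $H$, but it passes through a theorem on extending partial automorphisms, and some of its explicit cases already use graphs of exponential order. This leaves the general form of the question from \cite{halfway}.

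\begin{question}\label{q:size}
Does every non-complete graph $H$ have an $H$-deletion-saturated graph of order polynomial, or even linear, in $|V(H)|$? What about $H$-induced-saturated graphs, for large nontrivial $H$?
\end{question}

\subsection{Our results}

We answer Question~\ref{q:size}. In both settings a near-linear bound holds and a linear bound does not. Logarithms are to base two.

\begin{theorem}\label{thm:main}
There exists $h_0\in\poi$ with the following property. Let $H$ be a nontrivial graph on $h\geq h_0$ vertices, and let $n$ be an integer with
$$h(\log h)^{250}\leq n\leq 2^{h^{1/250}}.$$
Then there is an $H$-induced-saturated graph on $n$ vertices. In fact, there are at least $2^{n^2/400}$ of them up to isomorphism.
\end{theorem}

Thus $\operatorname{indsat}(n,H)=0$ throughout this range. A power of the logarithm is unavoidable, even in the one-sided problems:

\begin{theorem}\label{thm:lower}
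For every sufficiently large $h\in\poi$, there is a nontrivial bipartite graph $H$ on $h$ vertices such that every graph that is $H$-addition-saturated, $\ol{H}$-deletion-saturated or $H$-induced-saturated has at least $h\sqrt{\log h}/20$ vertices.
\end{theorem}

All but at most one of the graphs in Theorem~\ref{thm:main} have an edge, and so are $H$-deletion-saturated. If $H$ is edgeless, then the $h$-vertex graph with one edge is $H$-deletion-saturated. We obtain the following, without using Theorem~\ref{thm:liu}.

\begin{corollary}
Let $f(h)$ be the least $n$ such that every non-complete $h$-vertex graph $H$ has an $H$-deletion-saturated graph on at most $n$ vertices. Then $f(h)=h(\log h)^{\Theta(1)}$. The same estimate holds for $H$-induced-saturated graphs, with $H$ ranging over nontrivial graphs.
\end{corollary}

With more vertices, the same construction gives a finite counterpart to Theorem~\ref{thm:infinite}. The \emph{degree} of a perturbation is the largest number of changed pairs containing one vertex.

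\begin{theorem}\label{thm:robust}
There exists $h_0\in\poi$ with the following property. Let $H$ be a nontrivial graph on $h\geq h_0$ vertices, and let $n$ be an integer with $h^4\leq n\leq 2^{h^{1/250}}$. Then there is an $H$-free graph $G$ on $n$ vertices such that no perturbation of $G$ of degree at most $h^{1/250}$ is $H$-free.
\end{theorem}

We have not optimized the exponents, and the correct power of $\log h$ remains open. The threshold $h_0$ is very large, so our results do not decide which small graphs $H$ have an $H$-induced-saturated graph.

Let us describe the construction. As in \cite{bonamy,liu}, we plant copies of $H$ that are wrong in one pair. The usual difficulty is that each planted copy brings many new pairs, which need planted copies of their own. We avoid it as follows. Choose distinct $a,a',b\in V(H)$ such that $b$ is adjacent to $a$ and not to $a'$. We arrange that every pair $xy$ of our graph has a companion $x'y$, which is an edge if and only if $xy$ is. In a planted copy, $x,x',y$ play the roles of $a,a',b$. Such a copy is wrong in exactly one pair whether or not $xy$ is an edge, so it can be planted without knowing which is the case. Consequently, polylogarithmically many structures, each on fewer than $2h$ vertices, can serve all pairs, including the pairs used to plant them.

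Everything that is not planted is chosen at random. This forces any copy of $H$ to agree with a planted copy in all but a few vertices, and we rule out those few by looking at degree sequences. No structural analysis of $H$ is needed.

In Section~\ref{sec:prelim}, we fix notation and reduce Theorems~\ref{thm:main} and \ref{thm:robust} to a single statement. Section~\ref{sec:construction} contains the construction. We show in Section~\ref{sec:critical} that changing pairs creates a copy of $H$, and in Section~\ref{sec:free} that the graph itself is likely to be $H$-free. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, which can be read independently.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\poi$ for the set of positive integers and $[N]$ for $\{1,\ldots,N\}$. Graphs are simple, $N_G(v)$ is the set of neighbors of $v$ in $G$, and $G[S]$ is the subgraph induced by $S$. A \emph{pair} consists of two distinct vertices, and its \emph{status} is either ``edge'' or ``non-edge''. We use one standard probabilistic estimate.

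\begin{theorem}[Hoeffding \cite{hoeffding}]\label{thm:hoeffding}
If $Z$ is a sum of at most $N$ independent random variables with values in $\{0,1\}$, then $\pr(|Z-\mathbb{E}Z|\geq x)\leq 2\exp(-2x^2/N)$ for every $x>0$.
\end{theorem}

\subsection{The general statement}
Both upper bounds are special cases of the following.

\begin{theorem}\label{thm:general}
Let $H$ be a nontrivial graph on $h$ vertices, where $h$ exceeds a suitable absolute constant. Let $n,r\in\poi$, let $m=2r+\lceil\log 2n\rceil$, and let $M$ be either $1$ or a prime with $2rh\leq M\leq 4rh$. Assume that
$$h\geq m^{240}\qquad\text{and}\qquad n\geq hM^2m^{240}.$$
Then there are at least $2^{n^2/(400r^2)}$ pairwise non-isomorphic $H$-induced-saturated graphs on $n$ vertices. If $M>1$, they can be chosen to have no $H$-free perturbation of degree at most $r$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:robust}, assuming Theorem~\ref{thm:general}]
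For Theorem~\ref{thm:main}, take $r=M=1$. Then $m\leq 2h^{1/250}$, and so $m^{240}\leq h$ for large $h$. If $n\geq h^2$, it follows that $n\geq hm^{240}$. Otherwise $m\leq 3\log h$, and again $hm^{240}\leq h(\log h)^{250}\leq n$.

For Theorem~\ref{thm:robust}, take $r=\lfloor h^{1/250}\rfloor$ and a prime $M$ between $2rh$ and $4rh$, which exists by Bertrand's postulate. Then $m\leq 4h^{1/250}$, and so $m^{243}\leq h$ for large $h$. Since $M\leq 2mh$, we have $hM^2m^{240}\leq h^3m^{243}\leq n$.
\end{proof}

\section{The construction}\label{sec:construction}

Until the end of Section~\ref{sec:free}, let $H,h,n,r,m,M$ be as in Theorem~\ref{thm:general}. Since $m\geq\log h$, we may assume that $m$ is large, and we do so without further comment. Let
$$k=m^5,\qquad L=m^{37},\qquad \tau=h/L,\qquad \Delta=h/m^{31}.$$
Note that $\tau\geq m^{203}$.

\subsection{Splitting $H$}
Since $H$ is nontrivial, some vertex $b$ has both a neighbor $a$ and a non-neighbor $a'\neq b$. Fix such vertices, and let $H_0=H\setminus\{a,a',b\}$. The next lemma divides $H_0$ into parts and selects the edge probability of our random graph. Its two outcomes are used only in Lemma~\ref{lem:onevertex}.

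\begin{lemma}\label{lem:split}
There exist a partition $(P_1,\ldots,P_{2m})$ of $V(H_0)$ into parts of cardinality at least $h/(3m)$, a map $\psi:V(H_0)\to[L]$ taking each value at most $2\tau$ times, and $p\in[1/3,2/3]$, such that one of the following holds.
\begin{enumerate}[{\rm (a)}]
\item\label{split_a} Every part contains a set of $m^7$ vertices on which $\psi$ is injective and whose degrees in $H$ pairwise differ by at least $3k$.
\item\label{split_b} If $A$ is $V(H)$ or the neighborhood of a vertex of $H$, then $|A\cap P_s|$ differs from $|A|/(2m)$ by at most $h^{2/3}$ for every $s\in[2m]$. Moreover, for all vertex degrees $d,d'$ of $H$ and every $\sigma\in[2m]$, we have
$$\left|\Big(1-\frac{\sigma}{2m}\Big)d+\frac{\sigma}{2m}\,ph-d'\right|>\Delta.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that $H$ has at least $m^{14}$ distinct degrees. List in increasing order the distinct degrees in $H$ of the vertices of $H_0$, and keep every $3k$-th one. This yields $2m^8$ vertices of $H_0$ whose degrees pairwise differ by at least $3k$. Put $m^7$ of them in each part, and give those in the same part distinct values of $\psi$. Distribute the remaining vertices as evenly as possible among the parts, and also among the values of $\psi$. Each value is then taken at most $2m+\lceil\tau\rceil\leq2\tau$ times, and \ref{split_a} holds. We take $p=1/2$.

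Now assume that $H$ has fewer than $m^{14}$ distinct degrees. Let $\psi$ take its values as evenly as possible, and place the vertices of $H_0$ in parts independently and uniformly at random. By Theorem~\ref{thm:hoeffding}, each of the at most $2m(h+1)$ estimates in the first sentence of \ref{split_b} fails with probability at most $2\exp(-h^{1/3})$. So some partition satisfies all of them, and its parts have cardinality at least $h/(2m)-h^{2/3}\geq h/(3m)$. Finally, each of the at most $2m^{29}$ triples $(d,d',\sigma)$ excludes an interval of values of $p$ of length at most $4m\Delta/h$. The total length excluded is at most $8/m<1/3$, so a suitable $p$ exists.
\end{proof}

\subsection{Fibers and bundles}
Take $7(L+2)$ \emph{colors}, and divide them into seven \emph{teams} of $L+2$ colors, indexed by $\mathbb{Z}_7$. Team $g$ \emph{beats} team $g'$ if $g'-g\in\{1,2,4\}$. This is the Paley tournament on seven vertices. No team beats itself, and of two distinct teams exactly one beats the other. Every element of $\mathbb{Z}_7$ is a difference of two elements of $\{1,2,4\}$, so any two teams, distinct or not, are both beaten by some team.

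Let $q$ be the least power of two with $q\geq 2r+4$. Then $q\leq 8r$ and $q\leq 2m$. Let $\Phi$ be a vector space over the field of order $q$, of least dimension subject to having at least $7(L+2)$ one-dimensional subspaces. Then
$$L\leq|\Phi|\leq 7(L+2)q^2\leq m^{40}\leq\tau.$$
Assign to each color $i$ its own one-dimensional subspace $U_i$ of $\Phi$.

Let $\Omega$ be a set of cardinality $\lceil n/|\Phi|\rceil$, and let $V=\Omega\times\Phi$. Then $n\leq|V|<n+|\Phi|\leq 2^m$. Give the elements of $\Omega$ distinct \emph{labels} in $\{0,1\}^m$, and color them as evenly as possible, so that each color is used at least $\lfloor n/m^{78}\rfloor$ times. The sets $\{\omega\}\times\Phi$ are the \emph{fibers}. A fiber and its vertices inherit the color, team and label of $\omega$.

For a color $i$, an \emph{$i$-line} is a set of the form $\{\omega\}\times(\gamma+U_i)$. Two distinct vertices lie on a common $i$-line for at most one color $i$. Let $F,F'$ be distinct fibers, of colors $i,i'$ respectively. A \emph{bundle} between them is the set of all $q^2$ pairs joining a given $i'$-line in $F$ to a given $i$-line in $F'$. Every pair that is not contained in a fiber belongs to exactly one bundle.

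A graph on $V$ is \emph{coherent} if any two pairs in the same bundle have the same status, and every pair contained in a fiber has the status that $aa'$ has in $H$. A triple $(x,x',y)$ of distinct vertices is \emph{tied} if $x$ and $x'$ lie on a common $j$-line, where $j$ is the color of $y$. In that case, $xy$ and $x'y$ either belong to the same bundle or are both contained in a fiber. Therefore:

\sta{\label{st:tied}If $(x,x',y)$ is tied, then in every coherent graph, $xx'$ has the status of $aa'$, and $xy$ has the same status as $x'y$.}

\subsection{Jobs and frames}
A \emph{job} consists of two colors $i,j$, three vectors $\alpha,\alpha',\beta\in\Phi$ with $\alpha-\alpha'\in U_j\setminus\{0\}$, and two sets $I,J\subseteq\Omega$, such that one of the following holds.
\begin{itemize}
\item For some $\ell\in[m]$ and $\eps\in\{0,1\}$, the set $I$ consists of the elements of color $i$ whose label has $\ell$-th bit $\eps$, and $J$ consists of the elements of color $j$ whose label has $\ell$-th bit $1-\eps$.
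\item We have $i=j$ and $\beta\notin\{\alpha,\alpha'\}$, and $I=J$ is the set of all elements of color $i$.
\end{itemize}
In both cases the sets
$$X=I\times\{\alpha\},\qquad X'=I\times\{\alpha'\},\qquad Y=J\times\{\beta\}$$
are pairwise disjoint. Their members are the \emph{terminals} of the job, and their \emph{roles} in the job are $a$, $a'$ and $b$, respectively. The number of jobs is at most $(m^{38})^2(m^{40})^2q(2m+1)\leq m^{159}$. Using the first bullet when $x$ and $y$ lie in distinct fibers, and the second otherwise, we see that:

\sta{\label{st:cover}For every tied triple $(x,x',y)$, there is a job with $x\in X$, $x'\in X'$ and $y\in Y$.}

For each job we now make the following choices. Pick a team that beats the teams of both $i$ and $j$, and call it the \emph{host} of the job. Pick $L$ colors $\kappa_1,\ldots,\kappa_L$ from the host, avoiding the at most two colors whose subspace contains a nonzero member of $\{\beta-\alpha,\beta-\alpha'\}$. Since $j$ is not in the host, we have:

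\sta{\label{st:oneterminal}For every $\kappa\in\{\kappa_1,\ldots,\kappa_L\}$, each $\kappa$-line contains at most one terminal of the job.}

For all $w\in V(H_0)$, $\eps\in\{0,1\}$ and $\xi\in\mathbb{Z}_M^2$, reserve a fiber $\{\omega\}\times\Phi$ of color $\kappa_{\psi(w)}$, and let $v(w,\eps,\xi)=(\omega,0)$. We say that the job \emph{owns} this fiber, and that $v(w,\eps,\xi)$ is a \emph{frame vertex} of the job, with \emph{role} $w$. Since $2hM^2m^{159}\leq\lfloor n/m^{78}\rfloor$, we can do this for all jobs without reserving any fiber twice.

The frame vertices of a job are partitioned into the \emph{pools}
$$\Pi_s^\eps=\{v(w,\eps,\xi):w\in P_s,\ \xi\in\mathbb{Z}_M^2\}\qquad(s\in[2m],\ \eps\in\{0,1\}).$$
Fix a map $\iota:V(H_0)\to\mathbb{Z}_M$ which is injective if $M>1$. A \emph{strand} of $\Pi_s^\eps$ is a set of the form
$$\big\{v\big(w,\eps,\xi+\iota(w)(t,t^2)\big):w\in P_s\big\}\qquad(\xi\in\mathbb{Z}_M^2,\ t\in\mathbb{Z}_M),$$
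and $t$ is its \emph{slope}. Each pool has $M^3$ strands, and each frame vertex lies on exactly one strand of each slope. When $M=1$, which is the case needed for Theorem~\ref{thm:main}, every pool is a single strand. When $M>1$, the parabola is a standard way to obtain a system of lines with no triangles, in the spirit of Ruzsa and Szemer\'edi \cite{rs}.

\begin{lemma}\label{lem:strands}
Two frame vertices lie on at most one common strand. If every two of three frame vertices lie on a common strand, then all three do.
\end{lemma}

\begin{proof}
We may assume that $M>1$. If distinct vertices $v(w,\eps,\xi)$ and $v(w',\eps,\xi')$ lie on a strand of slope $t$, then $w\neq w'$ and $\xi'-\xi=(\iota(w')-\iota(w))(t,t^2)$. This determines $t$, and hence the strand. For three vertices, adding the three such equations in cyclic order gives $\sum_{i=1}^3\lambda_i(1,t_i,t_i^2)=0$, where $\lambda_1,\lambda_2,\lambda_3$ are nonzero and $t_1,t_2,t_3$ are the slopes. Any three distinct vectors of the form $(1,t,t^2)$ are linearly independent. Hence $t_1=t_2=t_3$, and the three strands coincide.
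\end{proof}

\subsection{The random graph}
Each job \emph{prescribes} a status for the following pairs:
\begin{itemize}
\item every pair of its frame vertices that lie on a common strand, or whose roles are in different parts;
\item every pair joining a terminal $x\in X\cup X'$ to a vertex of $\Pi_s^\eps$, unless $s\leq m$ and $\eps$ differs from the $s$-th bit of the label of $x$; and
\item every pair joining a terminal $y\in Y$ to a vertex of $\Pi_s^\eps$, unless $s>m$ and $\eps$ differs from the $(s-m)$-th bit of the label of $y$.
\end{itemize}
In each case, the prescribed status is the status in $H$ of the pair formed by the two roles. The frame vertices of a job belong to its host, and its terminals belong to teams beaten by its host. So, for distinct fibers $F$ and $F'$, the following hold.

\sta{\label{st:same}If $F,F'$ are in the same team, then at most one pair between them is prescribed. If there is one, then $F,F'$ are owned by the same job, and the pair consists of their frame vertices.}

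\sta{\label{st:beat}If the team of $F$ beats the team of $F'$, then a pair between them can be prescribed only by a job that owns $F$. It then joins the frame vertex of $F$ to one of the at most three terminals of this job in $F'$.}

By \eqref{st:oneterminal}, \eqref{st:same} and \eqref{st:beat}, each bundle receives at most one prescription. A bundle that receives none is \emph{free}, and so are its pairs. (Pairs contained in a fiber are not free.) Let $G^+$ be the random coherent graph on $V$ in which every prescribed pair has its prescribed status, and every free bundle consists of edges with probability $p$, independently of the others.

Since $|V|-n<|\Phi|\leq|\Omega|$, we may fix a set $Z$ of $|V|-n$ vertices in distinct fibers, none of which is a frame vertex. Our graph is $G=G^+\setminus Z$. It has exactly $n$ vertices.

\subsection{Transversals}
A \emph{transversal} of a job is a set $T=T_1\cup\cdots\cup T_{2m}$, where each $T_s$ is a strand of $\Pi_s^{\eps_s}$ for some $\eps_s\in\{0,1\}$. It contains one vertex of each role in $V(H_0)$, and all its pairs are prescribed, so $G^+[T]$ is isomorphic to $H_0$. Also, $T$ has at most one vertex in each fiber and at most $2\tau$ vertices of each color.

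A terminal of the job \emph{fits} $T$ if all pairs joining it to $T$ are prescribed. For a terminal in $X\cup X'$ this means that its label is $(\eps_1,\ldots,\eps_m)$, and for a terminal in $Y$ that its label is $(\eps_{m+1},\ldots,\eps_{2m})$. Let $\widehat T$ consist of $T$ and the terminals that fit it. Since distinct fibers have distinct labels, \eqref{st:tied} gives the following.

\sta{\label{st:near}We have $|\widehat T|\leq h$. If equality holds, then $\widehat T=T\cup\{x,x',y\}$ for a tied triple $(x,x',y)\in X\times X'\times Y$. In that case, the bijection from $G^+[\widehat T]$ to $H$ given by the roles preserves the status of all pairs but one. The exception is $xy$ if $xy,x'y$ are both non-edges, and $x'y$ if they are both edges.}

\section{Changing pairs}\label{sec:critical}

The saturation property does not depend on the random choices.

\begin{lemma}\label{lem:critical}
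Let $G'$ be a perturbation of $G$. Assume that either exactly one pair is changed, or $M>1$ and the perturbation has degree at most $r$. Then $G'$ is not $H$-free.
\end{lemma}

\begin{proof}
Let $D$ be the set of changed pairs, let $uy\in D$, and let $j$ be the color of $y$. The $j$-line through $u$ has $q\geq2r+4$ vertices, of which at most one is in $Z$. So it contains a vertex $u'\notin Z\cup\{u,y\}$ with $uu',u'y\notin D$. Let $(x,x')=(u,u')$ if $uy\notin E(G)$, and let $(x,x')=(u',u)$ otherwise. Then $(x,x',y)$ is tied. Choose a job as in \eqref{st:cover}, and let $(\eps_1,\ldots,\eps_{2m})$ be the label of $x$ followed by the label of $y$. We claim that:

\sta{\label{st:intact}There is a transversal $T$ with $\widehat T=T\cup\{x,x',y\}$ such that $uy$ is the only pair of $D$ contained in $\widehat T$.}

For each $s\in[2m]$, choose a strand $T_s$ of $\Pi_s^{\eps_s}$ uniformly and independently. Then $x,x',y$ fit the resulting transversal $T$. If $|D|=1$, we are done, so assume that $M>1$. A given frame vertex lies in $T$ with probability at most $M^{-2}$, and by Lemma~\ref{lem:strands}, a given pair of frame vertices lies in $T$ with probability at most $M^{-3}$. At most $rhM^2$ pairs of $D$ join two frame vertices of the job, and at most $3r$ join a frame vertex to one of $x,x',y$. Hence the expected number of pairs of $D\setminus\{uy\}$ contained in $\widehat T$ is at most $rh/M+3r/M^2<1$. This proves \eqref{st:intact}.
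\medskip

Let $T$ be as in \eqref{st:intact}. Then $\widehat T\subseteq V(G)$, and by the choice of $(x,x')$, the exceptional pair in \eqref{st:near} is $uy$. Hence $G'[\widehat T]$ is isomorphic to $H$. This completes the proof of Lemma~\ref{lem:critical}.
\end{proof}

\section{Excluding $H$}\label{sec:free}

In this section we prove that $G^+$ is $H$-free with probability at least $1/2$. A set containing many free pairs is unlikely to induce $H$, so the work lies in understanding the other sets. We first describe how a vertex outside $\widehat T$ sees a transversal $T$.

\begin{lemma}\label{lem:profile}
Let $T=T_1\cup\cdots\cup T_{2m}$ be a transversal and let $z\in V\setminus\widehat T$. Then there exist $w\in V(H)$ and a nonempty set $\Sigma\subseteq[2m]$, not depending on the random choices, such that:
\begin{enumerate}[{\rm (a)}]
\item\label{profile_a} for $s\notin\Sigma$, the neighbors of $z$ in $T_s$ are the vertices whose roles lie in $N_H(w)$; and
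\item\label{profile_b} there is a set of at most three colors such that $zu$ is free for every $u\in\bigcup_{s\in\Sigma}T_s$ whose color is not in this set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be a transversal of the job $c$, and let $g$ be the host of $c$.

Suppose that $z$ is a frame vertex of $c$, with role $w\in P_s$. Take $\Sigma=\{s\}$. Then \ref{profile_a} holds. By Lemma~\ref{lem:strands}, $z$ shares a strand with at most one vertex of $T_s$, and so \ref{profile_b} follows from \eqref{st:same}.

Suppose that $z$ is a terminal of $c$, with role $w$. Let $\Sigma$ be the set of all $s$ for which the pairs joining $z$ to $T_s$ are not prescribed. It is nonempty because $z$ does not fit $T$. By \eqref{st:oneterminal} and \eqref{st:beat}, all of these pairs are free.

In the remaining cases, take $\Sigma=[2m]$ and any $w$. Let $u\in T$ have color $\kappa$, and assume that $zu$ is not free.
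\begin{itemize}
\item If $z$ is in team $g$, then by \eqref{st:same} the fiber of $z$ is owned by $c$. Moreover, either $u$ is in this fiber, or the $\kappa$-line through $z$ contains the frame vertex of this fiber. This leaves at most two possibilities for $\kappa$.
\item If $g$ beats the team of $z$, then by \eqref{st:beat} the $\kappa$-line through $z$ contains a terminal of $c$. This leaves at most three possibilities for $\kappa$.
\item If the team of $z$ beats $g$, then by \eqref{st:beat} the fiber of $z$ is owned by a job that has a terminal of color $\kappa$. This leaves at most two possibilities for $\kappa$.
\end{itemize}
This completes the proof of Lemma~\ref{lem:profile}.
\end{proof}

\begin{lemma}\label{lem:structure}
Let $S\subseteq V$ be a set of $h$ vertices containing at most $8m^3h$ free pairs. Then there is a transversal $T$ with $|S\setminus T|\leq k$.
\end{lemma}

\begin{proof}
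Call a vertex of $S$ \emph{quiet} if it forms a free pair with at most $\tau$ vertices of $S$. At most $16m^3h/\tau=16m^{40}\leq\tau$ vertices of $S$ are not quiet. We begin with a single job.

\sta{\label{st:onejob}Every job $c$ has a transversal $T$ such that at most $5m\tau$ vertices of $S$ lie in fibers that are owned by $c$ and do not meet $T$.}

Fix $s\in[2m]$. Let $R$ be the set of quiet vertices in the fibers that meet $\Pi_s^0\cup\Pi_s^1$, and for $u\in R$, let $u^*$ be the frame vertex in the fiber of $u$. If every two vertices of $R$ in distinct fibers form a free pair, then $|R|\leq|\Phi|+\tau\leq2\tau$, and we let $T_s$ be any strand of $\Pi_s^0$. Otherwise, choose $u_1,u_2\in R$ in distinct fibers such that $u_1u_2$ is not free. By \eqref{st:same}, $u_1^*$ and $u_2^*$ lie on a strand, which we take as $T_s$. All but at most $2\tau$ vertices $u\in R$ form a free pair with neither $u_1$ nor $u_2$, and for these vertices \eqref{st:same} and Lemma~\ref{lem:strands} give $u^*\in T_s$. Summing over $s$, and adding the vertices that are not quiet, we get at most $4m\tau+\tau$ exceptions. This proves \eqref{st:onejob}.

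\sta{\label{st:onecolor}Each color appears on at most $10m\tau$ vertices of $S$.}

We may assume that some quiet vertex $v$ has the given color. At most $2\tau$ vertices of $S$ lie in the fiber of $v$ or form a free pair with $v$. Suppose there are further vertices of this color in $S$. By \eqref{st:same}, they lie in fibers owned by the job that owns the fiber of $v$, and each such fiber contains at most $q$ of them. Apply \eqref{st:onejob} to this job. At most $2\tau$ fibers of our color meet the resulting transversal, so the total is at most $2\tau+5m\tau+2q\tau\leq10m\tau$. This proves \eqref{st:onecolor}.

\sta{\label{st:rough}There is a transversal $T$ with $|S\setminus T|\leq29m\tau$.}

The terminals of a job have at most two colors. So, by \eqref{st:beat} and \eqref{st:onecolor}, if a team contains a quiet vertex, then the teams that it beats contain at most $\tau+20m\tau<h/7$ vertices of $S$ in total. Let $g$ be a team containing at least $h/7$ vertices of $S$. Then $g$ contains a quiet vertex $v$, and no team that beats $g$ contains one. Thus at most $22m\tau$ vertices of $S$ are outside team $g$.

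Since $h/7>2\tau$, it follows from \eqref{st:same} that the fiber of $v$ is owned by some job $c$, and that all but at most $\tau$ vertices of $S$ in team $g$ lie in fibers owned by $c$. Let $T$ be given by \eqref{st:onejob} for $c$. Then the set $S'$ of vertices of $S$ in fibers meeting $T$ satisfies $|S\setminus S'|\leq28m\tau$.

Let $z\in S'\setminus T$. Then $z$ is not a frame vertex, so there is at most one color $\kappa$ for which the $\kappa$-line through $z$ contains a frame vertex. By \eqref{st:same}, $z$ forms a free pair with every vertex of $S'$ that is neither in the fiber of $z$ nor of that color. By \eqref{st:onecolor}, there are at least $h-28m\tau-\tau-10m\tau>\tau$ such vertices. Hence $z$ is not quiet, and so $|S'\setminus T|\leq\tau$. This proves \eqref{st:rough}.
\medskip

Let $T$ be as in \eqref{st:rough}. Since $|T|<|S|$, we also have $|T\setminus S|\leq29m\tau$. By Lemma~\ref{lem:profile}\ref{profile_b}, every $z\in S\setminus\widehat T$ forms a free pair with at least
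$$\frac{h}{3m}-6\tau-29m\tau\geq\frac{h}{4m}$$
vertices of $S\cap T$. Therefore $|S\setminus\widehat T|\leq32m^4$, and $|S\setminus T|\leq32m^4+3\leq k$. This completes the proof of Lemma~\ref{lem:structure}.
\end{proof}

It remains to exclude the sets that are close to a transversal. A union bound over all isomorphisms would be too wasteful here, and the choice of $p$ matters. For instance, if $H$ is a large clique together with one further vertex, then a vertex with random neighbors can replace that vertex as soon as it has the right degree. Lemma~\ref{lem:split} was designed for this step.

\begin{lemma}\label{lem:onevertex}
Let $T$ be a transversal, and let $S\subseteq V$ satisfy $|S|=h$ and $|S\setminus T|\leq k$. Then $G^+[S]$ is isomorphic to $H$ with probability at most $2^{-4m^6}$.
\end{lemma}

\begin{proof}
If $S\subseteq\widehat T$, then by \eqref{st:near}, $G^+[S]$ has $|E(H)|\pm1$ edges and the probability is zero. So let $z\in S\setminus\widehat T$, let $w$ and $\Sigma$ be as in Lemma~\ref{lem:profile}, and let $T_\Sigma=\bigcup_{s\in\Sigma}T_s$. Note that $|T\setminus S|\leq k$. Let $W$ be the set of all $u\in S\cap T_\Sigma$ such that $zu$ is free and is the only pair of its bundle contained in $S$.

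\sta{\label{st:W}There is a set of at most $k+3$ colors such that at most $2k$ vertices of $T_\Sigma\setminus W$ have a color outside this set. In particular, $|T_\Sigma\setminus W|\leq3k\tau$.}

Take the colors from Lemma~\ref{lem:profile}\ref{profile_b}, together with every color $\kappa$ such that the $\kappa$-line through $z$ contains another vertex of $S$. The fiber of $z$ contains at most $k$ other vertices of $S$, so we have taken at most $k+3$ colors. If $u\in T_\Sigma\setminus W$ has none of these colors, then either $u\in T\setminus S$, or the fiber of $u$ contains a vertex of $S\setminus T$. There are at most $2k$ such vertices $u$. Finally, $2\tau(k+3)+2k\leq3k\tau$. This proves \eqref{st:W}.
\medskip

Condition on the status of all free bundles except those containing a pair $zu$ with $u\in W$. This determines the graph $F=G^+[S\setminus\{z\}]$ and the neighbors of $z$ in $S\setminus W$. The vertices of $W$ remain adjacent to $z$ independently, each with probability $p$. It suffices to prove the bound under this conditioning.

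\sta{\label{st:many}The bound holds if Lemma~\ref{lem:split}\ref{split_a} holds.}

Let $A_t$ be the set of vertices of degree $t$ in $F$, let $\nu_t$ be the number of neighbors of $z$ in $A_t$, and let $\nu_{-1}=0$. Suppose that $G^+[S]$ is isomorphic to $H$. Then $z$ has degree $|E(H)|-|E(F)|$ in $G^+[S]$. So $F$ and $H$ determine the number of vertices other than $z$ that have degree $t$ in $G^+[S]$. This number equals $|A_t|-\nu_t+\nu_{t-1}$. By induction on $t$, every $\nu_t$ must take one particular value, determined by $F$ and $H$. The variables $\nu_t$ are independent, and if $A_t$ meets $W$, then $\nu_t$ takes any given value with probability at most $2/3$.

It is therefore enough to show that $W$ meets at least $m^7/2$ of the sets $A_t$, since $(2/3)^{m^7/2}\leq2^{-4m^6}$. Choose $s\in\Sigma$, and consider the $m^7$ vertices of $T_s$ whose roles are given by Lemma~\ref{lem:split}\ref{split_a}. Their colors are distinct, so by \eqref{st:W}, at least $m^7-3k-3\geq m^7/2$ of them lie in $W$. If a vertex of $S\cap T$ has a role of degree $d$ in $H$, then its degree in $F$ is between $d-k-3$ and $d+k$. As $3k>2k+3$, the vertices just found have distinct degrees in $F$. This proves \eqref{st:many}.

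\sta{\label{st:few}The bound holds if Lemma~\ref{lem:split}\ref{split_b} holds.}

Let $\sigma=|\Sigma|$, and let $d$ be the degree of $w$ in $H$. By Lemma~\ref{lem:profile}\ref{profile_a}, the number of neighbors of $z$ in $S\cap(T\setminus T_\Sigma)$ is within $k$ of $\sum_{s\notin\Sigma}|N_H(w)\cap P_s|$. By \eqref{st:W}, the expected number of its neighbors in $W$ is within $3k\tau$ of $p\sum_{s\in\Sigma}|P_s|$, and it has at most $3k\tau+k$ other neighbors in $S$. So the expected degree of $z$ in $G^+[S]$ differs from
$$\Big(1-\frac{\sigma}{2m}\Big)d+\frac{\sigma}{2m}\,ph$$
by at most $2mh^{2/3}+6k\tau+2k\leq\Delta/2$. By the choice of $p$, it differs from every degree of $H$ by more than $\Delta/2$. By Theorem~\ref{thm:hoeffding}, the degree of $z$ in $G^+[S]$ equals a degree of $H$ with probability at most
$$2\exp\Big(-\frac{\Delta^2}{2h}\Big)=2\exp\Big(-\frac{h}{2m^{62}}\Big)\leq2^{-4m^6}.$$
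This proves \eqref{st:few}, and completes the proof of Lemma~\ref{lem:onevertex}.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Consider an injection from $V(H)$ to $V$ whose image contains more than $8m^3h$ free pairs. Since $q^2\leq4m^2$, these pairs belong to more than $2mh$ bundles. So the injection is an isomorphism onto an induced subgraph of $G^+$ with probability at most $(2/3)^{2mh}$. There are at most $2^{mh}$ injections, so the probability that this happens for one of them is at most $(8/9)^{mh}$.

By Lemma~\ref{lem:structure}, the vertex set $S$ of any other induced copy of $H$ satisfies $|S\setminus T|\leq k$ for some transversal $T$. There are at most $m^{159}(2M^3)^{2m}\leq2^{9m^2}$ transversals. Given $T$, the set $S$ is determined by $S\setminus T$ and $T\setminus S$, so there are at most $(2^m+1)^{2k}$ choices for it. In all there are at most $2^{3m^6}$ choices for $(T,S)$. By Lemma~\ref{lem:onevertex}, $G^+$ is $H$-free with probability at least
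$$1-(8/9)^{mh}-2^{-m^6}\geq1/2.$$
Whenever $G^+$ is $H$-free, so is $G$, and then by Lemma~\ref{lem:critical}, $G$ has all the required properties.

It remains to count. There are $|\Phi|^2/q^2$ bundles between any two fibers, and by \eqref{st:same} and \eqref{st:beat}, all but at most three are free. So the number $N$ of free bundles is at least $n^2/(3q^2)$. Each outcome of $G^+$ has probability at most $(2/3)^N$. Distinct outcomes give distinct graphs $G$, because every bundle has a pair disjoint from $Z$. Since $n!\leq2^{mn}$ and $q\leq8r$, the number of isomorphism classes obtained is at least
$$\frac{(3/2)^N}{2\cdot n!}\geq2^{n^2/(6q^2)}\geq2^{n^2/(400r^2)}.$$
This completes the proof of Theorem~\ref{thm:general}.
\end{proof}

\section{The lower bound}\label{sec:lower}

Here we prove Theorem~\ref{thm:lower}; the notation of Sections~\ref{sec:construction}--\ref{sec:free} is no longer in force. Let $h$ be large, let $t=\lceil h/2\rceil$, and let $s=\lceil t^{1/5}\rceil$. The graph $H$ will be nearly complete bipartite, so that almost every vertex distinguishes the two ends of a given edge. It will also be rigid enough that a vertex of a small graph cannot often play many different roles.

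\begin{lemma}\label{lem:rigid}
There is a bipartite graph $H$ with bipartition $(A,B)$, where $|A|=h-t$ and $|B|=t$, such that the following hold.
\begin{enumerate}[{\rm (a)}]
\item\label{rigid_a} Every vertex of $B$ has at most $2t^{9/10}$ non-neighbors in $A$.
\item\label{rigid_b} Let $A'\subseteq A$ and $B'\subseteq B$ have cardinality $s$, and let $\varphi:A'\to A$ and $\varphi':B'\to B$ be injections such that $\varphi$ has no fixed point. Then there are at least three choices of $(u,v)\in A'\times B'$ for which $uv$ and $\varphi(u)\varphi'(v)$ differ in status.
\end{enumerate}
\end{lemma}

\begin{proof}
Make each pair between $A$ and $B$ a non-edge with probability $\pi=t^{-1/10}$, independently. By Theorem~\ref{thm:hoeffding}, \ref{rigid_a} holds with probability $1-o(1)$.

Fix $A',B',\varphi,\varphi'$ as in \ref{rigid_b}; there are at most $t^{4s}$ choices. The pairs $u\varphi(u)$ form a graph of maximum degree at most two, so there exists $A''\subseteq A'$ with $|A''|\geq s/3$ and $\varphi(A'')\cap A''=\varnothing$. For $(u,v)\in A''\times B'$, the events that $uv$ and $\varphi(u)\varphi'(v)$ have the same status are independent, and each has probability $1-2\pi(1-\pi)\leq1-\pi$. Hence \ref{rigid_b} fails with probability at most $t^{4s}s^4(1-\pi)^{s^2/3-2}$. This is $o(1)$ because $\pi s\geq t^{1/10}$.
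\end{proof}

The last step of the next proof is a separation argument of the kind used by Katona and Szemer\'edi \cite{katona} for covering a complete graph with bipartite graphs.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $H$ be as in Lemma~\ref{lem:rigid}. Since $H$ has more than one non-edge, an $H$-induced-saturated graph is not complete, and so it is $H$-addition-saturated. By complementation, it is therefore enough to consider an $H$-addition-saturated graph $G$. Let $n=|V(G)|$. Then $n\geq h$, and we may assume that $n\leq t\log t$.

For each non-edge $xy$ of $G$, fix an isomorphism $f_{xy}$ from $H$ to an induced subgraph of $G+xy$. Since $G$ is $H$-free, one of $x,y$ is in $f_{xy}(A)$ and the other is in $f_{xy}(B)$. The image of $B$ under any of these maps is a stable set of $G$ of cardinality $t$; fix one such set $S$. Choose a pair $xy$ in $S$ uniformly at random, and let $f=f_{xy}$.

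For $z\in V(G)$ and $a\in A$, let $p_{z,a}=\pr(f(a)=z)$, and define $v_{z,a}\in\mathbb{R}^{V(G)}$ by
$$v_{z,a}(u)=\pr\big(f(a)=z\text{ and }u\in f(B)\big).$$
The entries of $v_{z,a}$ lie between $0$ and $p_{z,a}$ and have sum $tp_{z,a}$. Thus $\|v_{z,a}\|^2\leq tp_{z,a}^2$ in the Euclidean norm. We claim that:

\sta{\label{st:orthogonal}We have $\sum_z\sum_{a\neq a'}\langle v_{z,a},v_{z,a'}\rangle\leq st$, where the inner sum is over ordered pairs.}

Let $g$ be an independent copy of $f$. Let $N_A$ be the number of vertices $z$ such that $z=f(a)=g(a')$ for distinct $a,a'\in A$, and let $N_B=|f(B)\cap g(B)|$. The sum in \eqref{st:orthogonal} is the expectation of $N_AN_B$. Each of $f,g$, viewed as a map into $G$, preserves the status of all pairs but one. So if $N_A,N_B\geq s$, then suitable restrictions of $g^{-1}\circ f$ contradict Lemma~\ref{lem:rigid}\ref{rigid_b}. Hence one of $N_A,N_B$ is less than $s$, and both are at most $t$. This proves \eqref{st:orthogonal}.
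\medskip

Let $\gamma>0$, and take any numbers $c_{z,a}\in[0,\gamma]$. By two applications of the Cauchy--Schwarz inequality, and then by \eqref{st:orthogonal},
\begin{equation}\label{eq:cs}
\frac{t^2}{n^2}\Big(\sum_{z,a}c_{z,a}p_{z,a}\Big)^2\leq\sum_z\Big\|\sum_ac_{z,a}v_{z,a}\Big\|^2\leq t\sum_{z,a}(c_{z,a}p_{z,a})^2+\gamma^2st.
\end{equation}
For $a\in A$, let $V_a=\{z\in V(G):p_{z,a}\geq t^{-1/5}\}$. Let
$$K=\sum_{a\in A}|V_a|\qquad\text{and}\qquad\mu=\sum_{a\in A}\pr(f(a)\notin V_a).$$

\sta{\label{st:heavy}We have $\mu\leq2nt^{-1/10}$ and $K\leq2n^2/t$.}

First apply \eqref{eq:cs} with $\gamma=1$, taking $c_{z,a}=1$ if $z\notin V_a$ and $c_{z,a}=0$ otherwise. Since $\sum_{z,a}p_{z,a}=|A|\leq t$, we get $\mu^2\leq(n^2/t)(t^{4/5}+s)$, which gives the first bound. Next apply \eqref{eq:cs} with $\gamma=t^{1/5}$, taking $c_{z,a}=1/p_{z,a}$ if $z\in V_a$ and $c_{z,a}=0$ otherwise. Since $\gamma^2s\leq t$, we get $K^2\leq(n^2/t)(K+t)$. This gives the second bound if $K\geq t$, and otherwise the bound holds because $n\geq t$. This proves \eqref{st:heavy}.
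\medskip

For $a\in A$, let $E_a$ be the event that $x$ and $y$ have the same neighbors in $V_a$ in the graph $G$. The vertices of $S$ fall into at most $2^{|V_a|}$ classes according to their neighbors in $V_a$, so by convexity,
$$\pr(E_a)\geq2^{-|V_a|}-1/t.$$
On the other hand, name the chosen pair so that $x\in f(A)$ and $y\in f(B)$. By Lemma~\ref{lem:rigid}\ref{rigid_a}, for all but at most $2t^{9/10}+1$ vertices $a\in A$, the vertex $f(a)$ is adjacent in $G$ to $y$ and not to $x$. For each of these $a$, the event $E_a$ implies that $f(a)\notin V_a$. Taking expectations, and using \eqref{st:heavy} and $n\leq t\log t$, we obtain
$$\sum_{a\in A}2^{-|V_a|}\leq1+\sum_{a\in A}\pr(E_a)\leq\mu+2t^{9/10}+2\leq t^{11/12}.$$
By convexity and \eqref{st:heavy}, the left-hand side is at least $|A|\,2^{-K/|A|}\geq(t-1)2^{-3n^2/t^2}$. It follows that $3n^2/t^2\geq(\log t)/13$, and so
$$n\geq t\sqrt{(\log t)/39}\geq h\sqrt{\log h}/20.$$
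This completes the proof of Theorem~\ref{thm:lower}.
\end{proof}

\end{document}
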